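\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{conjecture}[mainthm]{Conjecture}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\es}{\varnothing}
\newcommand{\sm}{\smallsetminus}
\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Cl}{\mathsf{C}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\diag}{diag}

\title{Flag spheres are rigid in almost twice their dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
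The graph of a simplicial $(d-1)$-sphere is rigid in $\RR^d$. Chudnovsky and Nevo conjectured that for flag spheres with $d\ge5$ it is also rigid in $\RR^{d+1}$. We prove their conjecture for every $d\ge27$. For large $d$ we prove much more: the graph is rigid in dimension $2d-O(\sqrt d)$. This is best possible up to the constant in the error term.

It follows that a flag $(d-1)$-sphere on $n$ vertices has at least $(2d-O(\sqrt d))n-2d^2$ edges. This confirms the flag lower bound conjecture (Gal's inequality $\gamma_2\ge0$) up to a factor $1-O(d^{-1/2})$, uniformly in $n$. The results hold for all flag normal pseudomanifolds, and come from a general criterion for rigidity in terms of the connectivity of links.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph on at least $D+1$ vertices, and let $\p:V\to\RR^D$. An \defn{infinitesimal motion} of $(G,\p)$ is a map $\q:V\to\RR^D$ satisfying
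\[
 \langle \p(u)-\p(v),\,\q(u)-\q(v)\rangle=0\qquad\text{for all }\{u,v\}\in E.
\]
The coefficient matrix $\R(G,\p)$ of this linear system is the \defn{rigidity matrix}. Its rank is largest when $\p$ is \defn{generic}, meaning that its coordinates are algebraically independent over $\mathbb Q$, and it never exceeds $D|V|-\binom{D+1}2$. We call $G$ \defn{$D$-rigid} when the generic rank attains this value. By a theorem of Asimow and Roth~\cite{AR}, this happens exactly when a generic placement of $G$ in $\RR^D$ admits no non-trivial continuous deformation preserving the edge lengths. Counting rows, we see that a $D$-rigid graph satisfies
\begin{equation}\label{eq:count}
 |E|\ge D|V|-\binom{D+1}{2}.
\end{equation}

Our subject is the rigidity of the graph $G(\Delta)$ formed by the vertices and edges of a finite simplicial complex $\Delta$. The \defn{link} of a face $\sigma$ is the complex $\lk\sigma=\{\tau:\tau\cap\sigma=\es,\ \tau\cup\sigma\in\Delta\}$. We say that $\Delta$ is a \defn{normal $(d-1)$-pseudomanifold} if all its facets have $d$ vertices, each face with $d-1$ vertices lies in exactly two facets, and each face with at most $d-2$ vertices (including $\es$) has a connected link. Triangulations of spheres, and of all connected closed manifolds, are examples. For $d\ge3$, the graph of such a complex is $d$-rigid, by results of Kalai~\cite{Kal} and Fogelsanger~\cite{Fog}. Together with~\eqref{eq:count}, this gives the Lower Bound Theorem for the number of edges. Stacked spheres show that $d$ cannot be increased in general.

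A complex is \defn{flag} if every clique of its graph is a face. Flag spheres are expected to be both more rigid and denser than general spheres.

\begin{conjecture}[Chudnovsky and Nevo~\cite{CN}]\label{conj:CN}
For $d\ge5$, the graph of every flag $(d-1)$-sphere is $(d+1)$-rigid.
\end{conjecture}

\begin{conjecture}[Gal~\cite{Gal}; see also~\cite{LN}]\label{conj:Gal}
Every flag $(d-1)$-sphere on $n$ vertices has at least $(2d-3)n-2d(d-2)$ edges.
\end{conjecture}

Conjecture~\ref{conj:Gal} is the inequality $\gamma_2\ge0$, and equality holds for the $(d-2)$-fold suspension of a cycle. For $d=4$ it is the theorem of Davis and Okun~\cite{DO}, from which Gal deduced the case $d=5$. For large $d$, the best general bounds that we know of have the form $(d+c)n$ with $c<1$, which is about half of the prediction. Chudnovsky and Nevo~\cite{CN} obtained $c$ of order $1/d$ for large $n$, and Novik and Zheng~\cite{NZ} reached $c=1/2-o(1)$.\footnote{The statements attributed to~\cite{CN,NZ} are quoted from memory. Our proofs do not use them.} Our first result settles Conjecture~\ref{conj:CN} in all but finitely many dimensions.

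\begin{mainthm}\label{thm:plusone}
For $d\ge27$, the graph of every flag normal $(d-1)$-pseudomanifold is $(d+1)$-rigid.
\end{mainthm}

As $d$ grows, the truth turns out to be about twice the conjectured dimension.

\begin{mainthm}\label{thm:flag}
Let $d\ge2$ and $1\le D\le 2d-\sqrt{8d}-4\log d-16$. Then the graph of every flag normal $(d-1)$-pseudomanifold is $D$-rigid.
\end{mainthm}

The second-order term in Theorem~\ref{thm:flag} is sharp up to a factor of two. Indeed, the boundary of the $d$-dimensional cross-polytope is a flag sphere whose graph is $K_{2d}$ minus a perfect matching. For this graph,~\eqref{eq:count} reads $\binom{2d-D}{2}\ge d$, which forces $D<2d-\sqrt{2d}$.

Combining Theorem~\ref{thm:flag} with~\eqref{eq:count}, we obtain an asymptotic form of Conjecture~\ref{conj:Gal}.

\begin{maincor}\label{cor:edges}
For $d\ge2$, every flag normal $(d-1)$-pseudomanifold on $n$ vertices has at least
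\[
 \bigl(2d-\sqrt{8d}-4\log d-17\bigr)n-2d^2
\]
edges. This is at least $1-O(d^{-1/2})$ times the bound in Conjecture~\ref{conj:Gal}, uniformly in $n$.
\end{maincor}

Flagness enters the proofs only through the connectivity of links. A graph is \defn{$t$-connected} if it has more than $t$ vertices and cannot be disconnected by deleting fewer than $t$ of them. For $t\le0$ we regard every graph as $t$-connected. Theorem~\ref{thm:flag} follows from the next criterion, which applies to arbitrary complexes.

\begin{mainthm}\label{thm:local}
Let $D\ge1$ and $h\ge2\sqrt D+4\log D+10$ be integers. Let $\Delta$ be a simplicial complex in which $G(\lk\sigma)$ is $(D-|\sigma|)$-connected for every face $\sigma$ with $0\le|\sigma|\le h$. Then $G(\Delta)$ is $D$-rigid.
\end{mainthm}

For comparison, Vill\'anyi~\cite{Vil} proved that $D(D+1)$-connected graphs are $D$-rigid, and with no hypothesis on links the quadratic bound is needed. The depth $h$ in Theorem~\ref{thm:local} has the right order: the cross-polytope satisfies the connectivity hypothesis with $D=2d-h-2$, and is not $D$-rigid if $\binom{h+2}{2}<d$.

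Our proof builds on the argument of Krivelevich, Lew and Michaeli~\cite{KLM} for graphs of large minimum degree. They pass to the rigidity closure, find there a vertex whose neighbourhood is a clique (using Vill\'anyi's method), and grow this clique until it contains every vertex. We run the growth step inside links, gluing stars as in~\cite{Kal}. The main new point is how to find a clique to start from, since the degrees in $G(\Delta)$ may be only linear in $D$. We call a face \emph{loose} if its star does not span a clique in the closure. Vill\'anyi's method gives a loose vertex that lies in few loose edges. We then enlarge this face one vertex at a time, keeping it loose and reducing the number of its loose extensions as fast as possible. After $O(\sqrt D)$ steps the remaining extensions must span an almost complete graph. A minimum degree condition shows that this graph is rigid, and so it provides the required clique.

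The criterion also applies to complexes that are not flag. A \defn{missing face} is a minimal set of vertices that is not a face, so flag complexes are those whose missing faces all have two vertices. Nevo~\cite{Nev} proposed lower bounds for the face numbers of spheres without large missing faces. We obtain the following.

\begin{mainthm}\label{thm:missing}
Let $d\ge2$ and $j\ge1$, and let $\Delta$ be a normal $(d-1)$-pseudomanifold whose missing faces have at most $j+1$ vertices. Then $G(\Delta)$ is $D$-rigid whenever
\[
 1\le D\le\Bigl(1+\frac1j\Bigr)(d-1)-\frac{\sqrt{8d}+4\log d+14}{j}.
\]
\end{mainthm}

The factor $1+1/j$ is optimal. To see this for $j\ge2$, let $j$ divide $d$, and join a large stacked $(j-1)$-sphere with $d/j-1$ copies of the boundary of a $j$-simplex. The resulting sphere has a vertex of degree $d+d/j-1$, so it is not $(d+d/j)$-rigid.

\medskip
Section~\ref{sec:prelim} collects the facts we need about closures and links. In Section~\ref{sec:dense} we prove the minimum degree condition for almost complete graphs. Section~\ref{sec:loose} contains the proofs of the results stated above.

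\paragraph{Notation}
For a face $\sigma$, we write $L(\sigma)$ for the vertex set of $\lk\sigma$, and $S(\sigma)=\sigma\cup L(\sigma)$ for the vertex set of its star. Note that $S(\tau)\subseteq S(\sigma)$ whenever $\sigma\subseteq\tau$. We abbreviate $\sigma\cup\{u\}$ to $\sigma+u$. For a set $C$ of vertices of a graph $H$, we denote by $N_H(C)$ the set of vertices outside $C$ with a neighbour in $C$. A \defn{separator} of $H$ is a set $X$ such that $H-X$ has at least two components. Logarithms are natural unless a base is indicated.

\section{Preliminaries}\label{sec:prelim}

\subsection{The closure of a graph}

The \defn{$D$-closure} $\Cl_D(G)$ is obtained from $G$ by adding every pair of vertices whose addition does not increase the generic rank of the rigidity matrix. A graph equal to its $D$-closure is \defn{$D$-closed}. The graph $\Cl_D(G)$ is $D$-closed, and so is every induced subgraph of a $D$-closed graph. A graph on at least $D+1$ vertices is $D$-rigid precisely when its $D$-closure is complete.

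We use two known lemmas. The first is a standard gluing property, immediate from~\cite[Lemma~2.1]{KLM}.

\begin{lemma}\label{lem:glue}
In a $D$-closed graph, the union of two cliques with at least $D$ common vertices is a clique.
\end{lemma}

The second comes from the work of Vill\'anyi~\cite{Vil}, and is stated and proved in this form in~\cite[Lemma~3.1]{KLM}.

\begin{lemma}\label{lem:simplicial}
Every $D$-closed graph of minimum degree at least $D(D+1)$ has a vertex whose neighbourhood is a clique.
\end{lemma}

\subsection{Connectivity of links}

Let $\Delta$ be a normal $(d-1)$-pseudomanifold whose missing faces have at most $j+1$ vertices, and let $\sigma$ be a face with $|\sigma|<d$. Then $\lk\sigma$ is a normal $(d-|\sigma|-1)$-pseudomanifold, and its missing faces also have at most $j+1$ vertices. Indeed, if $\tau$ is a missing face of $\lk\sigma$, then $\sigma\cup\tau$ contains a missing face of $\Delta$, and that missing face must contain $\tau$.

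For $k\ge1$, put
\[
 c_j(k)=k-1+\left\lceil\frac{k-1}{j}\right\rceil,
\]
so that $c_1(k)=2k-2$. The case $j=1$ of the next lemma is due to Athanasiadis~\cite{Ath}; for connectivity bounds involving larger missing faces, see~\cite{AGV}. We include a short proof.

\begin{lemma}\label{lem:conn}
Let $k\ge1$, and let $\Gamma$ be a normal $(k-1)$-pseudomanifold whose missing faces have at most $j+1$ vertices. Then $G(\Gamma)$ is $c_j(k)$-connected.
\end{lemma}

\begin{proof}
We first show, by induction on $k$, that $\Gamma$ has at least $k+\lceil k/j\rceil>c_j(k)$ vertices. Since $\Gamma$ is not a simplex, it has a missing face $\tau$, say with $i+1$ vertices, where $1\le i\le j$. The link of an $i$-element subset of $\tau$ avoids $\tau$. It has at least $k-i+\lceil (k-i)/j\rceil$ vertices, by induction if $i<k$ and trivially if $i=k$. Adding the $i+1$ vertices of $\tau$ gives the bound.

It remains to bound the size of separators, which is trivial for $k=1$. We use the following observation.
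\begin{quote}
$(\ast)$ If $X$ is an inclusion-minimal separator of $G(\Gamma)$ and $x\in X$, then $X\cap L(x)$ is a separator of $G(\lk x)$.
\end{quote}
This holds because, by minimality, $x$ has neighbours in two components of $G(\Gamma)-X$.

For $k\ge2$, no separator is a face. This is clear for $k=2$, when $\Gamma$ is a cycle. For $k\ge3$, a separating face would contain a minimal separator $X$, which is non-empty since $\Gamma$ is connected. By $(\ast)$, for $x\in X$ the set $X\sm\{x\}$ would be a separating face of $\lk x$, contrary to induction.

Now let $k\ge2$, assume the lemma for smaller $k$, and suppose that $X$ is a minimal separator with $|X|<c_j(k)$. We show, by induction on $i\le j$, that every $i$-element set $\tau\subseteq X$ is a face and that $X\sm\tau$ is a minimal separator of $G(\lk\tau)$. This is true for $i=0$. Suppose it holds for $\tau$ with $|\tau|=i<j$, and let $x\in X\sm\tau$. Then $\tau+x$ is a face. By $(\ast)$ applied to $\lk\tau$, the graph $G(\lk(\tau+x))$ has a minimal separator $X'\subseteq X\sm(\tau+x)$. Since $i+1\le j$,
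\[
 |X'|\ge c_j(k-i-1)\ge c_j(k)-i-2\ge |X\sm(\tau+x)|.
\]
Hence $X'=X\sm(\tau+x)$, which completes the inductive step.

In particular, $X\sm\tau\subseteq L(\tau)$ for every $\tau\subseteq X$ with $|\tau|\le j$. So every subset of $X$ with at most $j+1$ elements is a face. Thus $X$ contains no missing face and is itself a face, a contradiction.
\end{proof}

\section{Almost complete graphs}\label{sec:dense}

We need a minimum degree condition for $D$-rigidity that remains useful when the number of vertices is very close to $D$, a range not covered by~\cite{KLM}. Closely related results, for complements of graphs of bounded degree, were obtained by Haslegrave, Michaeli and Nixon~\cite{HMN}. Our proof passes to affine dependencies. This is the duality between rigidity and symmetric tensors described by Brakensiek, Dhar, Gao, Gopi and Zhang~\cite{BDGGZ}. We then count dimensions.

\begin{proposition}\label{prop:dense}
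Let $D\ge1$ and $r\ge0$, and let $H$ be a graph on $n=D+1+r$ vertices. Suppose that the complement of $H$ has maximum degree at most $r/4$ and at most $\binom{r+1}2$ edges. Then $H$ is $D$-rigid.
\end{proposition}

\begin{proof}
If $r=0$ then $H$ is complete, so assume $r\ge1$. Let $\cM$ be the space of complex symmetric $n\times n$ matrices that vanish on the diagonal and on the edges of $H$. For $1\le\rho\le n$, let $\cM_\rho$ be the set of matrices of rank $\rho$ in $\cM$, and put
\[
 m_\rho=\min\left\{\binom{r+1}2,\ \frac{\rho r}4\right\}.
\]

\begin{claim}\label{cl:matrices}
$\dim\cM_\rho\le m_\rho$.
\end{claim}

\begin{proof}
The first bound holds since $\dim\cM\le\binom{r+1}{2}$. For the second, a symmetric matrix $M$ of rank $\rho$ has a non-singular principal submatrix $M_{I,I}$ with $|I|=\rho$, and then $M=M_{*,I}\,M_{I,I}^{-1}\,M_{I,*}$. So $M$ is a rational function of its rows indexed by $I$. For $M\in\cM$, these rows have at most $\rho r/4$ positions that may be non-zero. There are only finitely many choices of $I$.
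\end{proof}

\begin{claim}\label{cl:isotropic}
For $M\in\cM_\rho$, the set $T_M=\{A\in\CC^{n\times r}:A^\T MA=0\}$ has codimension at least $m_\rho$.
\end{claim}

\begin{proof}
After a change of basis, $M$ is the direct sum of the $\rho\times\rho$ identity matrix and a zero matrix. The condition becomes $B^\T B=0$, where $B$ consists of the first $\rho$ rows of $A$. If such a matrix $B$ has rank $i$, then its column space is a totally isotropic $i$-dimensional subspace of $\CC^\rho$, so $i\le\min\{r,\rho/2\}$. These subspaces form a variety of dimension $i(\rho-i)-\binom{i+1}2$, and $ir$ further parameters determine $B$. Hence the solutions of rank $i$ have codimension
\[
 f(i)=(r-i)(\rho-i)+\binom{i+1}2.
\]
If $\rho\ge2r$, then $\rho-i\ge r$, and
\[
 f(i)\ge r(r-i)+\binom{i+1}2\ge\binom{r+1}2.
\]
If $\rho<2r$, we use $\rho-i\ge\rho/2$ to obtain
\[
 f(i)\ge\frac{(r-i)\rho}{2}+\frac{i^2}{2}
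 =\frac{\rho r}2-\frac{\rho^2}8+\frac12\Bigl(i-\frac\rho2\Bigr)^2\ge\frac{\rho r}4. \qedhere
\]
\end{proof}

The set $T_M$ does not change when $M$ is multiplied by a non-zero scalar. By Claims~\ref{cl:matrices} and~\ref{cl:isotropic}, the union of the sets $T_M$ over $M\in\cM_\rho$ therefore has dimension at most $(m_\rho-1)+(nr-m_\rho)<nr$. Real matrices are Zariski dense in $\CC^{n\times r}$. So we can choose a real matrix $A$ of rank $r$, whose column space contains no standard basis vector, such that
\begin{equation}\label{eq:nonisotropic}
 A^\T MA\ne0\qquad\text{for every non-zero }M\in\cM.
\end{equation}
As the column space contains no standard basis vector, some $\lambda\in\RR^n$ with no zero entry is orthogonal to it. The space $\cM$ is invariant under $M\mapsto\diag(\lambda)M\diag(\lambda)$. We may therefore replace $A$ by $\diag(\lambda)A$, keeping~\eqref{eq:nonisotropic}, and assume that $A^\T\mathbf 1=0$.

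The kernel of $A^\T$ has dimension $D+1$. Extend $\mathbf 1$ to a basis of this kernel, and use the $D$ new vectors as the coordinates of a map $\p:V(H)\to\RR^D$. The image of $\p$ affinely spans $\RR^D$, and every column $\alpha$ of $A$ satisfies $\sum_u\alpha_u=0$ and $\sum_u\alpha_u\p(u)=0$.

Let $\q$ be an infinitesimal motion of $(H,\p)$, and set $M_{uv}=\langle\p(u)-\p(v),\q(u)-\q(v)\rangle$. Then $M\in\cM$. For any two columns $\alpha,\beta$ of $A$,
\[
 \alpha^\T M\beta=\sum_{u,v}\alpha_u\beta_v\bigl(\langle\p(u),\q(u)\rangle+\langle\p(v),\q(v)\rangle-\langle\p(u),\q(v)\rangle-\langle\p(v),\q(u)\rangle\bigr)=0,
\]
since each of the four terms sums to zero. By~\eqref{eq:nonisotropic}, $M=0$. Thus $(H,\p)$ has the same infinitesimal motions as $(K_n,\p)$. Since $\p$ affinely spans $\RR^D$, the matrix $\R(K_n,\p)$ has rank $Dn-\binom{D+1}2$. Hence so does $\R(H,\p)$, and $H$ is $D$-rigid.
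\end{proof}

\section{Loose faces}\label{sec:loose}

In the first two subsections we fix integers $D\ge1$ and $h\ge2$, and a complex $\Delta$ such that
\begin{equation}\label{eq:hyp}
 G(\lk\sigma)\text{ is $(D-|\sigma|)$-connected for every face $\sigma$ with $|\sigma|\le h$.}
\end{equation}
In particular, $\Delta$ has at least $D+1$ vertices. Let $G=\Cl_D(G(\Delta))$. A face $\sigma$ is \defn{loose} if $S(\sigma)$ is not a clique of $G$. Every subset of a loose face is loose, and $G(\Delta)$ is $D$-rigid if and only if the empty face is not loose. For a face $\sigma$, define
\[
 W(\sigma)=\{u\in L(\sigma):\sigma+u\text{ is loose}\},
 \qquad
 r(\sigma)=|\sigma|+|W(\sigma)|-D-1.
\]

\subsection{Growing cliques}

The next lemma says that a clique on $\sigma\cup W(\sigma)$ would spread to the whole star of $\sigma$.

\begin{lemma}\label{lem:grow}
Let $\sigma$ be a loose face with $|\sigma|\le h-1$. Then $\sigma\cup W(\sigma)$ is not a clique of $G$. Moreover, if $G(\lk\sigma)$ is $t$-connected, then $|W(\sigma)|\ge t$. In particular, $r(\sigma)\ge-1$.
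\end{lemma}

\begin{proof}
Write $s=|\sigma|$, $\Lambda=G(\lk\sigma)$ and $W=W(\sigma)$. The last assertion follows from the second by taking $t=D-s$. If $W=L(\sigma)$ then the first two are immediate, so assume that $W\ne L(\sigma)$.

For each $u\in L(\sigma)\sm W$, the set $S(\sigma+u)=\sigma\cup\{u\}\cup N_\Lambda(\{u\})$ is a clique of $G$. Suppose that $u,u'\in L(\sigma)\sm W$ are adjacent in $\Lambda$. Both $S(\sigma+u)$ and $S(\sigma+u')$ contain $\sigma$, the vertices $u$ and $u'$, and all neighbours of $u'$ in $G(\lk(\sigma+u))$. By~\eqref{eq:hyp} there are at least $D-s-1$ such neighbours, so the two cliques have at least $D$ common vertices.

Let $C$ be a component of $\Lambda-W$. Applying Lemma~\ref{lem:glue} along a spanning tree of $C$, we find that
\[
 K_C=\bigcup_{u\in C}S(\sigma+u)=\sigma\cup C\cup N_\Lambda(C)
\]
is a clique of $G$. Since $\sigma$ is loose, $K_C\ne S(\sigma)$. Hence $N_\Lambda(C)$ is a separator of $\Lambda$. It is contained in $W$, which proves that $|W|\ge t$.

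By~\eqref{eq:hyp} we also have $|N_\Lambda(C)|\ge D-s$, so $K_C$ meets $\sigma\cup W$ in at least $D$ vertices. If $\sigma\cup W$ were a clique, Lemma~\ref{lem:glue} would let us add the cliques $K_C$ to it one at a time. Then $S(\sigma)$ would be a clique, a contradiction.
\end{proof}

\subsection{A descending chain}

We first find a loose vertex for which $r$ is bounded in terms of $D$ alone.

\begin{lemma}\label{lem:start}
If $G(\Delta)$ is not $D$-rigid, then there is a loose vertex $v$ with $r(\{v\})\le D^2-1$.
\end{lemma}

\begin{proof}
The empty face is loose, so the set $Z=W(\es)$ of loose vertices is non-empty by Lemma~\ref{lem:grow}. For each $v\in Z$, the set $W(\{v\})$ lies in the neighbourhood of $v$ in $G[Z]$. By Lemma~\ref{lem:grow}, this neighbourhood is not a clique. The graph $G[Z]$ is $D$-closed, so by Lemma~\ref{lem:simplicial} it has a vertex $v$ of degree at most $D(D+1)-1$. Then $r(\{v\})=|W(\{v\})|-D\le D^2-1$.
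\end{proof}

Next we show that $r$ can always be decreased, and by a large amount when it is large.

\begin{lemma}\label{lem:step}
Let $\sigma$ be a loose face with $|\sigma|\le h-1$, and write $r=r(\sigma)$. There are a vertex $u\in W(\sigma)$ and an integer $a\ge1$ such that $r(\sigma+u)\le r-a$, and
\begin{equation}\label{eq:alt}
 a>\frac r4\qquad\text{or}\qquad a\,|W(\sigma)|>r(r+1).
\end{equation}
\end{lemma}

\begin{proof}
The graph $H=G[\sigma\cup W(\sigma)]$ has $D+1+r$ vertices, and by Lemma~\ref{lem:grow} it is not complete. Let $a\ge1$ be the maximum degree of its complement. The vertices of $\sigma$ are adjacent to all other vertices of $H$. So the complement has at most $a|W(\sigma)|/2$ edges, and its maximum degree is attained at some $u\in W(\sigma)$.

If $w\in W(\sigma+u)$, then $w$ is adjacent to $u$, and $w\in W(\sigma)$ because subsets of loose faces are loose. Hence $|W(\sigma+u)|\le|W(\sigma)|-1-a$, that is, $r(\sigma+u)\le r-a$.

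If $r\le0$, the first alternative in~\eqref{eq:alt} holds. Otherwise $H$ is a $D$-closed graph on more than $D+1$ vertices that is not complete, so it is not $D$-rigid. Proposition~\ref{prop:dense} now gives~\eqref{eq:alt}.
\end{proof}

Suppose that $G(\Delta)$ is not $D$-rigid. Starting from Lemma~\ref{lem:start} and applying Lemma~\ref{lem:step} repeatedly, we obtain loose faces
\[
 \sigma_1\subset\sigma_2\subset\dots\subset\sigma_{h-1},\qquad|\sigma_s|=s.
\]
We call this a \defn{descending chain}. We write $r_s=r(\sigma_s)$, and let $a_s$ be the integer that Lemma~\ref{lem:step} provides for $\sigma_s$. Thus
\begin{equation}\label{eq:chain}
 D^2-1\ge r_1>r_2>\dots>r_{h-1}\ge-1.
\end{equation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that $G(\Delta)$ is not $D$-rigid, and take a descending chain. Put $t=\lceil\log_{4/3}(3D)\rceil$ and $b=\lceil\sqrt D\,\rceil$. Since $t\le3.5\log D+5$ and $2b\le2\sqrt D+2$, we have $2+t+2b\le h-1$. So all the indices below belong to the chain.

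We have $|W(\sigma_s)|\le r_s+D+1$. Hence, whenever $r_s\ge1$, the alternatives in~\eqref{eq:alt} give
\begin{equation}\label{eq:rec}
 r_{s+1}<\max\left\{\frac{3r_s}4,\ \frac{r_sD}{r_s+D}\right\}.
\end{equation}
The maximum equals its first term if $r_s\ge D/3$, and its second term if $r_s\le D/3$. We follow the chain in three stages.

First, $r_{1+t}\le D/3$. Otherwise $r_s>D/3$ for all $s\le 1+t$, and~\eqref{eq:rec} gives $r_{1+t}<(3/4)^tD^2\le D/3$.

Second, $r_{1+t+b}<\sqrt D$. This is clear if $r_{1+t+b}\le0$. If not, then $1\le r_s\le D/3$ for $1+t\le s\le1+t+b$. By~\eqref{eq:rec}, each of these $b$ steps increases $1/r_s$ by more than $1/D$. Therefore $1/r_{1+t+b}>b/D\ge1/\sqrt D$.

Third, $r_{1+t+b}\le b-1$, and every further step decreases $r_s$ by at least one. So $r_{2+t+2b}\le-2$, which contradicts~\eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:flag} and~\ref{thm:missing}]
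Theorem~\ref{thm:flag} is the case $j=1$ of Theorem~\ref{thm:missing}, so we prove the latter. Let $h=\lceil\sqrt{8d}+4\log(2d)+10\rceil$. Since $D\le2d$, this value is large enough for Theorem~\ref{thm:local}. Moreover, $h\le\sqrt{8d}+4\log d+14$. Hence, for every $s\le h$,
\[
 D-s\le\Bigl(1+\frac1j\Bigr)(d-1)-\frac sj-s=\Bigl(1+\frac1j\Bigr)(d-s-1).
\]
Let $\sigma$ be a face with $|\sigma|=s\le h$. If $s\ge d-1$, then $D-s\le0$ and there is nothing to check. Otherwise the right-hand side is at most $c_j(d-s)$, so $G(\lk\sigma)$ is $(D-s)$-connected by Lemma~\ref{lem:conn}. Theorem~\ref{thm:local} now applies.
\end{proof}

For Theorem~\ref{thm:plusone} we use the same chain, and take advantage of the fact that the links are more highly connected than~\eqref{eq:hyp} requires.

\begin{proof}[Proof of Theorem~\ref{thm:plusone}]
Put $D=d+1$ and $h=d-3$. By Lemma~\ref{lem:conn}, the link of a face with $s\le h$ vertices has a $(2d-2s-2)$-connected graph. As $2d-2s-2\ge D-s$, condition~\eqref{eq:hyp} holds. Suppose that $G(\Delta)$ is not $D$-rigid, and take a descending chain.

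Let $1\le s\le d-7$. Lemma~\ref{lem:grow} gives $|W(\sigma_s)|\ge2d-2s-2$, so
\[
 r_s\ge d-s-4\ge3
 \qquad\text{and}\qquad
 |W(\sigma_s)|=r_s+d+2-s\le2r_s+6.
\]
If $a_s\le r_s/4$, then $a_s|W(\sigma_s)|\le r_s(r_s+3)/2\le r_s(r_s+1)$, contrary to~\eqref{eq:alt}. Hence $4a_s\ge r_s+1$, and $r_{s+1}+1\le\frac34(r_s+1)$. It follows that
\[
 4\le r_{d-7}+1\le(3/4)^{d-8}(d+1)^2.
\]
The right-hand side is less than $3.4$ at $d=27$, and it decreases from then on. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:edges}]
Let $x=\sqrt{8d}+4\log d+17$ and $D=\lfloor2d-x+1\rfloor$, so that $2d-x<D<2d$. If $D\le0$, the first assertion is trivial. Otherwise Theorem~\ref{thm:flag} and~\eqref{eq:count} give at least $Dn-\binom{D+1}2\ge(2d-x)n-2d^2$ edges.

Let $B=(2d-3)n-2d(d-2)$ be the conjectured bound. The first paragraph of the proof of Lemma~\ref{lem:conn} shows that $n\ge2d$, so $B\ge(d-1)n$. Our bound falls short of $B$ by $(x-3)n+4d\le(x-1)n$. This is at most $\frac{x-1}{d-1}B=O(d^{-1/2})B$.
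\end{proof}

\section{Concluding remarks}

We have shown that the largest dimension in which all flag $(d-1)$-spheres are rigid lies between $2d-(2+o(1))\sqrt{2d}$ and $2d-\sqrt{2d}$. It would be interesting to know whether the cross-polytope is always the least rigid example.

Conjecture~\ref{conj:CN} is not settled here for $5\le d\le26$. Sharper minimum degree conditions would shorten the descending chain and lower the constant $27$, but we expect the smallest cases to need a different idea. For $d=5$, for instance, the star of a vertex of the cross-polytope has too few edges to be $6$-rigid.

Nor do we prove the exact inequality of Conjecture~\ref{conj:Gal}. It cannot be obtained from~\eqref{eq:count} alone, because the cross-polytope is not $(2d-3)$-rigid for $d\ge4$. A natural next step is to replace the error term $O(\sqrt d)$ in Corollary~\ref{cor:edges} by an absolute constant.

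\begin{thebibliography}{99}

\bibitem{AGV} K.~Adiprasito, A.~Goodarzi and M.~Varbaro, \emph{Connectivity of pseudomanifold graphs from an algebraic point of view}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem{AR} L.~Asimow and B.~Roth, \emph{The rigidity of graphs}, Trans. Amer. Math. Soc. 245 (1978), 279--289.

\bibitem{Ath} C.~A.~Athanasiadis, \emph{Some combinatorial properties of flag simplicial pseudomanifolds and spheres}, Ark. Mat. 49 (2011), 17--29.

\bibitem{BDGGZ} J.~Brakensiek, M.~Dhar, J.~Gao, S.~Gopi and Z.~Zhang, \emph{Rigidity matroids and linear algebraic matroids with applications to matrix completion and tensor codes}, preprint (2024).

\bibitem{CN} M.~Chudnovsky and E.~Nevo, \emph{Stable sets in flag spheres}, European J. Combin. 110 (2023).

\bibitem{DO} M.~W.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. 5 (2001), 7--74.

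\bibitem{Fog} A.~Fogelsanger, \emph{The generic rigidity of minimal cycles}, Ph.D. thesis, Cornell University, 1988.

\bibitem{Gal} \'S.~R.~Gal, \emph{Real root conjecture fails for five- and higher-dimensional spheres}, Discrete Comput. Geom. 34 (2005), 269--284.

\bibitem{HMN} J.~Haslegrave, P.~Michaeli and A.~Nixon, \emph{Rigidity of complements of bounded-degree graphs}, arXiv:2609.05058 (2026).

\bibitem{Kal} G.~Kalai, \emph{Rigidity and the lower bound theorem~1}, Invent. Math. 88 (1987), 125--151.

\bibitem{KLM} M.~Krivelevich, A.~Lew and P.~Michaeli, \emph{Minimum degree conditions for graph rigidity}, Bull. Lond. Math. Soc. 58 (2026). Lemma numbers refer to the arXiv version of December 2024.

\bibitem{LN} F.~H.~Lutz and E.~Nevo, \emph{Stellar theory for flag complexes}, Math. Scand. 118 (2016), 70--82.

\bibitem{Nev} E.~Nevo, \emph{Remarks on missing faces and generalized lower bounds on face numbers}, Electron. J. Combin. 16(2) (2009).

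\bibitem{NZ} I.~Novik and H.~Zheng, recent preprint on lower bounds for the $g$-numbers of spheres without large missing faces.

\bibitem{Vil} S.~Vill\'anyi, \emph{Every $d(d+1)$-connected graph is globally rigid in $\RR^d$}, J. Combin. Theory Ser. B 173 (2025).

\end{thebibliography}

\end{document}
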